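\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\SLE}{\mathrm{SLE}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\osc}{osc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Conformal Invariance for the Critical Hard-Core Model on $\Z^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The hard-core model on $\Z^2$ passes, as its activity grows, from a disordered phase to two ordered phases, one even and one odd. Computations have long indicated that this transition is in the universality class of the Ising model. We prove this for the contours. At every activity at which the model passes between uniqueness and phase coexistence, the contour separating even from odd boundary conditions in a Jordan domain converges to $\SLE_3$.

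The proof uses neither an exact solution nor a small parameter, and it does not need the value of the critical activity. It has two main ingredients. First, switching clusters between two independent copies, before and after shifting one copy by a lattice step, substitutes for the spin-flip symmetry that the model lacks. This yields Pfaffian identities and total positivity in the scaling limit. Second, we show that these identities determine the limiting transfer operator of a strip, and we pass from strips to arbitrary domains by reflection positivity.

\bigskip\noindent
2020 \textit{Mathematics subject classification:} 60K35, 60J67, 82B20, 82B27
\end{abstract}

\section{Introduction}

The {\em hard-core measure} with activity $\lambda>0$ on a finite graph gives each independent set $I$ a probability proportional to $\lambda^{|I|}$. The vertices of $I$ are {\em occupied} and the others are {\em vacant}. A {\em Gibbs measure} on $\Z^2$ is a law on independent sets whose conditional distribution in each finite region, given the rest, is the corresponding hard-core measure. There is {\em phase coexistence} if there is more than one Gibbs measure. Dobrushin \cite{Dob} showed that this happens for large $\lambda$, when the particles crowd onto either the even or the odd vertices.

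The transition is believed to occur at a single activity, close to $3.796$ \cite{BET}. Uniqueness is known for $\lambda<2.538$ \cite{SSSY}. Blanca, Chen, Galvin, Randall and Tetali \cite{BCGRT} proved coexistence for $\lambda>5.3506$, by counting the contours that separate even regions from odd ones. In high dimensions the location of the transition is now known asymptotically \cite{HP,Kee}. Our subject is what the contours of the planar model look like at the transition itself.

\begin{definition}
An activity is {\em critical} if it is a boundary point of the set of activities at which the hard-core model on $\Z^2$ has phase coexistence.
\end{definition}

Thus critical activities exist, they lie in $[2.538,5.3506]$, and conjecturally there is exactly one. Series and transfer matrix calculations (see, e.g., \cite{BET,KBD}) indicate that the critical model has the same scaling limit as the critical Ising model, whose interfaces converge to the Schramm--Loewner evolution $\SLE_3$ \cite{CDHKS}. Ising scaling limits have been established for some models that are not exactly solvable, notably weak perturbations of the Ising model \cite{CGG,OAI}. For finite-range ferromagnets of any strength, Aizenman, Duminil-Copin, Tassion and Warzel \cite{ADTW} proved that critical boundary correlations are asymptotically Pfaffian. These results do not reach the hard-core model. It has no known solution, it is not a weak perturbation of a solved model, and its two phases can be exchanged only by moving the lattice.

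Each face of $\Z^2$ has an {\em odd diagonal}, joining its two odd vertices, and an {\em even diagonal}. To {\em pin} a vertex is to require it to be vacant. A {\em Dobrushin domain} is bounded by a simple path of odd diagonals (the {\em plus arc}), a disjoint simple path of even diagonals (the {\em minus arc}), and two lattice edges $a,b$ joining their ends. All vertices on the two arcs are pinned, so the plus arc favors the even phase and the minus arc favors the odd phase.

The {\em contour} runs from $a$ to $b$ through the midpoints of edges with two vacant ends. When it enters a face through an edge $xy$, with $x$ odd, it examines the other odd vertex of that face. If that vertex is vacant, the contour leaves by the other edge at $y$. If it is occupied, or lies across the minus arc, the contour leaves by the other edge at $x$.

\begin{theorem}\label{thm-main}
Let $\lambda$ be critical, and let $\Omega$ be a Jordan domain with distinct boundary points $a,b$. Let $\Omega_\delta$ be Dobrushin domains of $\delta\Z^2$ whose two arcs converge uniformly, as curves, to the two arcs of $\partial\Omega$ between $a$ and $b$. Then as $\delta\to0$ the contour converges in law, in the uniform metric modulo reparametrization, to chordal $\SLE_3$ in $\Omega$ from $a$ to $b$.
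\end{theorem}

The first contribution of this paper is a substitute for spin-flip symmetry. Given two independent samples $I$ and $J$, we may exchange them on any component of $I\triangle J$. This is the basis of disagreement percolation \cite{vdBS}. We may equally exchange $I$ and $J+e$, where $e=(1,0)$; this uses the same shift that drives the Peierls argument in \cite{BCGRT}. In the Ising model the two analogous operations commute. Here they do not, but we show that at a critical activity the failure is invisible at large scales. It follows that partition functions with changes of boundary condition inherit, in the limit, two properties of planar Ising boundary correlations: the Pfaffian formula \cite{GBK} and the total positivity found by Lis \cite{Lis}. The idea that a Pfaffian structure can emerge at criticality from an approximate switching argument is due to \cite{ADTW}.

The second contribution is a route from these two properties to conformal invariance. They show that a strip carries free fermions with an unknown spectrum. Widening the strip gives a differential equation for the spectrum, which we solve. Reflection positivity then extends the stress tensor holomorphically throughout a domain, and we recover the Ward identity of conformal field theory \cite{BPZ,Cardy}. Reflection positivity and analytic continuation also play a central role in recent work on the six-vertex model \cite{DKLM,ADHLM}.

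In Section \ref{sec-walls} we introduce walls, and state the two theorems on which Theorem \ref{thm-main} rests. Section \ref{sec-main} develops crossing estimates and deduces Theorem \ref{thm-main}. The two theorems are proved in Sections \ref{sec-strip} and \ref{sec-cov}, and Section \ref{sec-remarks} contains some remarks.

\section{Walls}\label{sec-walls}

From now on $\lambda$ is critical, unless we say otherwise. Pinned odd vertices are {\em plus pins} and pinned even vertices are {\em minus pins}. Consider a horizontal strip of $\delta\Z^2$, of width $w+o(1)$, in whose top and bottom rows alternate vertices are pinned. This is how a horizontal piece of the boundary of a Dobrushin domain looks. A {\em wall} is a place where two consecutive vertices of a boundary row are left unpinned. The sign of the pins changes at a wall.

A column has one of four types $ij\in\{0,1\}^2$, where $i$ and $j$ indicate whether its bottom and top vertices are pinned. Let $V_{ij}$ be the space of functions on its independent sets. Consecutive columns are joined by the symmetric kernel $\lambda^{(|\xi|+|\xi'|)/2}{\bf 1}[\xi\cap\xi'=\emptyset]$. Away from walls the types alternate between $00$ and $11$, or between $01$ and $10$. Discard the null spaces of these two kernels, and use their polar decompositions to identify $V_{00}$ with $V_{11}$ and $V_{01}$ with $V_{10}$. This gives two Hilbert spaces: $\cH_0$, in which the two sides have equal signs, and $\cH_1$, in which they have opposite signs.

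On $\cH_0\oplus\cH_1$ a step without a wall is now a positive operator. We divide all steps by its largest eigenvalue on $\cH_0$, write it as $e^{-\delta H}$, and call the corresponding Perron vector $|0\rangle$. A step across a bottom wall joins types $00$ and $01$. It is a self-adjoint operator exchanging $\cH_0$ and $\cH_1$, and we write it as $n_\delta\psi$, where $n_\delta>0$ is a normalization independent of $w$. A top wall similarly gives $n_\delta\psi'$.

Put $\psi(x)=e^{-xH}\psi e^{xH}$. Walls at $x_1<\dots<x_{2n}$ multiply the partition function of the strip by $n_\delta^{2n}\langle0|\psi(x_1)\cdots\psi(x_{2n})|0\rangle$. On a cylinder of circumference $\beta$, with the sign of the other side summed over, the vacuum expectation is replaced by $\langle\,\cdot\,\rangle_\beta=\Tr(\,\cdot\,e^{-\beta H})/\Tr e^{-\beta H}$.

We say that $(H,\psi,\psi')$ {\em converges} if, in ordered eigenbases of $H$ and for every $\eps>0$, the operator $e^{-\eps H}$ converges in trace norm, and $e^{-\eps H}\psi e^{-\eps H}$ and $e^{-\eps H}\psi'e^{-\eps H}$ converge in Hilbert--Schmidt norm. Eigenvalues tending to infinity are dropped.

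\begin{theorem}\label{thm-strip}
Every sequence $\delta\to0$ has a subsequence for which there are $n_\delta$ and $\nu>0$ with the following property. For every $w>0$ the triples $(H,\psi,\psi')$ are precompact, and every limit is unitarily equivalent to
$$
H=\sum_{k\ge1}E_ka_k^*a_k,\qquad
\psi=\sqrt{\tfrac{\pi}{W}}\sum_{k\ge1}(a_k+a_k^*),\qquad
\psi'=\sqrt{\tfrac{\pi}{W}}\sum_{k\ge1}(-1)^{k-1}(a_k^*-a_k)\,\Gamma .
$$
Here $W=\nu w$ and $E_k=(k-\frac12)\pi/W$, the $a_k$ are the annihilation operators of a fermionic Fock space, and $\Gamma$ is the parity of the particle number.
\end{theorem}

In the next theorem the arcs of a Dobrushin domain may touch themselves and each other, without crossing.

\begin{theorem}\label{thm-cov}
Along the subsequence of Theorem \ref{thm-strip}, let $\Omega_\delta$ be Dobrushin domains whose arcs have parametrizations with a common modulus of continuity, and let $(\Omega_\delta,a_\delta)\to(\Omega,a)$ in the Carath\'eodory sense. Suppose that each $\Omega_\delta$ is a lattice half-plane in a fixed neighborhood of a horizontal segment $\sigma$, away from $a$. Let $Z_\delta(b)$ be the partition function when the second change of sign is a wall at $b\in\sigma$. Then
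\begin{equation}\label{eq-cov}
\frac{Z_\delta(c)}{Z_\delta(b)}\longrightarrow\left|\frac{\varphi'(c)}{\varphi'(b)}\right|^{1/2}\qquad(b,c\in\sigma),
\end{equation}
where $\varphi$ maps $\Omega$ onto the upper half-plane, conformally in the coordinate $z=x+i\nu y$, and $\varphi(a)=\infty$.
\end{theorem}

We will see in Section \ref{subsec-mart} that $\nu=1$.

\section{Proof of convergence (Theorem \ref{thm-main})}\label{sec-main}

Section \ref{subsec-cross} states the probabilistic estimates used throughout the paper. Their longer proofs are deferred to Section \ref{subsec-crossproofs}. Section \ref{subsec-mart} deduces Theorem \ref{thm-main} from Theorem \ref{thm-cov}.

\subsection{Crossings and their properties}\label{subsec-cross}

Write $I\ge J$ if $I$ contains all even vertices of $J$ and $J$ contains all odd vertices of $I$. Every hard-core measure on a bipartite graph satisfies the FKG lattice condition for this order. Plus pins increase the measure and minus pins decrease it. We use monotonicity, the FKG inequality and conditioning on extremal crossings freely. We ignore rounding, and assume that all radii exceed a fixed number of lattice steps. The positive constants $c,C,\alpha$ may depend on $\lambda$ and on shapes, but never on scale.

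A {\em plus path} is a path of odd diagonals all of whose vertices are vacant. A {\em strong plus path} is a lattice path all of whose even vertices are occupied; a plus path runs alongside it. Minus paths are defined by exchanging parities. A strong plus path cannot be crossed by a minus path, a strong minus path or a contour.

For a pair $(I,J)$, call a vertex {\em open} if it is even and in $I\setminus J$, or odd and in $J\setminus I$. Call it {\em anti-open} if it is open for $(J,I)$. Each component of $I\triangle J$ is entirely open or entirely anti-open. To {\em switch} a component is to exchange $I$ and $J$ on it. An open path is a strong plus path of $I$ and a strong minus path of $J$, so its existence is increasing in $I$ and decreasing in $J$.

A {\em condition} on a set of vertices declares each of them vacant, free or occupied. These three options are in increasing order at even vertices and in decreasing order at odd ones. Let $A,A'$ be disjoint non-adjacent sets, and let $Z(\xi,\zeta)$ be the partition function with conditions $\xi$ on $A$ and $\zeta$ on $A'$. Given feasible conditions $\xi\ge\xi'$ and $\zeta\ge\zeta'$, sample $I$ under $(\xi,\zeta)$ and $J$ independently under $(\xi',\zeta')$. A {\em source} is an open vertex at which switching would violate a condition.

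\begin{lemma}\label{lem-switch}
We have
$$
\frac{Z(\xi,\zeta')Z(\xi',\zeta)}{Z(\xi,\zeta)Z(\xi',\zeta')}
=\P(\text{\rm no open path joins a source in $A$ to a source in $A'$}).
$$
\end{lemma}

\begin{proof}
On this event, switch the components containing sources in $A'$. The new pair obeys $(\xi,\zeta')$ and $(\xi',\zeta)$, and has the same weight. The inverse map switches the components at which switching violates a condition on $A'$. These are anti-open, so switching them respects the conditions on $A$.
\end{proof}

Write this ratio as $e^{-\kappa}$. The quantity $\kappa\ge0$ is additive along chains of conditions, so it is largest for the extreme conditions. Call its largest value $\kappa(A,A')$. Changing the condition on $A'$ changes the probability of any event on $A$, and any ratio $Z(\xi,\cdot)/Z(\xi',\cdot)$, by a factor of at most $e^{2\kappa(A,A')}$.

\begin{lemma}\label{lem-rsw}
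Let $B$ be a ball. Suppose that in $20B$ the copy $I$ has only plus pins and the independent copy $J$ has only minus pins. Then, whatever the conditions outside $20B$, with probability at least $c$ there is an open circuit in $2B$ surrounding $B$.
\end{lemma}

In particular, one copy with only plus pins in $20B$ has a strong plus circuit there with probability at least $c$. By FKG such circuits can be chained along any curve. The turning rule of the introduction, started from all edges with two vacant ends, produces a family of disjoint contours, and Lemma \ref{lem-rsw} has two standard consequences for them in a region without pins. First, a contour joins radii $r$ and $R$ with probability at most $C(r/R)^\alpha$. Second, the number of contour crossings of a rectangle of fixed shape has an exponential tail. Indeed, explore the crossings in order. The unexplored region is bordered by a path of one sign, and a strong path of that sign rules out further crossings with probability at least $c$.

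Call a ball $B$ {\em clean} if $20B$ avoids $A\cup A'$ and contains pins of at most one sign. A family of balls is a {\em screen} if every path from $A$ to $A'$ meets one of them.

\begin{lemma}\label{lem-mix}
If there is a screen of $N$ clean balls, then $\kappa(A,A')\le CN$. If there are $k$ such screens, and the enlarged balls of different screens are disjoint, then $\kappa(A,A')\le C_Ne^{-c_Nk}$.
\end{lemma}

\begin{proof}
Surround each ball by a plus circuit of $J$ if its pins are plus, and by a minus circuit of $I$ otherwise. These events are decreasing in $I$ and increasing in $J$. So they all occur with probability at least $c^N$, whatever happens outside the enlarged balls, and together they block all open paths. Now apply Lemma \ref{lem-switch}.
\end{proof}

This argument is local, so it also applies on cylinders and on flat surfaces with boundary. By the Markov property it compares any two graphs that agree on a neighborhood of $A$. We refer to it as {\em mixing}.

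The last two estimates concern a flat boundary. Let $Q_r$ be the half-box of radius $r$ at a boundary point.

\begin{lemma}\label{lem-touch}
Suppose that in $Q_\rho$ the graph is a half-plane, $J$ has plus boundary, and $I$ has no conditions at depth greater than $\eta$. The probability that an open path joins $\partial Q_\rho$ to a vertex of $Q_{\rho/2}$ at depth at most $\eta$ tends to $0$ as $\eta/\rho\to0$, uniformly in everything else.
\end{lemma}

\begin{lemma}\label{lem-harnack}
Consider a half-plane with plus boundary, in which the pinned odd vertices of the boundary row are instead given an activity $t\in[0,\lambda]$. Let $f,f'$ be increasing functions of the configuration in $Q_r$, and let $R\ge100r$. Write $f_R$ for the conditional expectation of $f$ given the configuration outside $Q_R$, and assume that $f_R$ and $f'_R$ are not constant. Then the following hold, uniformly in $t,f,f'$.
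\begin{enumerate}
\item There is $\theta>0$ with $\osc(f_R-\theta f'_R)\le C(r/R)^\alpha\osc f_R$.
\item In a strip of width between $2R$ and $CR$, changing from plus to minus an arc of length $R$ on the opposite side, facing $Q_R$, lowers $\E f$ by at least $c\osc f_R$.
\end{enumerate}
\end{lemma}

\subsection{The martingale argument}\label{subsec-mart}

We use the theorem of Kemppainen and Smirnov \cite{KS}. Suppose that, at every stopping time, the conditional probability of an unforced crossing of an annulus of sufficiently large modulus is at most $1/2$. Then the curves are tight, every limit is a Loewner curve that can be parametrized by capacity, and the driving functions converge with the curves.

Exploring the contour leaves a Dobrushin domain, once the neighbors of the occupied odd vertices that were seen are added to the minus arc. An unforced crossing takes place in a component of the annulus whose pins have one sign. By Lemma \ref{lem-rsw}, strong paths of that sign block all such components with probability at least $c$ at each scale. So the theorem applies. Pass to a subsequence as in Theorem \ref{thm-strip}, and understand conformality in the coordinate $x+i\nu y$.

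Suppose first that $\Omega_\delta$ is a horizontal half-plane near $b$. Let $Z^{(n)}_\delta(c)$ be the partition function of the domain left after $n$ steps, with the wall moved from $b$ to a nearby point $c$. The ratio $Z^{(n)}_\delta(c)/Z^{(n)}_\delta(b)$ is the conditional expectation of a fixed likelihood ratio. So it is a martingale while the contour stays away from $[b,c]$, and it is bounded by mixing.

Map $(\Omega;a,b)$ to the half-plane with marked points $0$ and $\infty$, and let $x$ be the image of $c$. Let $g_t$ and $U_t$ be the Loewner maps and the driving function of a limit curve. Stop when $t+|U_t|$ reaches a generic value $R$, and take $|x|$ large. Theorem \ref{thm-cov} applies to the slit domains, and shows that
$$
\frac{x\,g_t'(x)^{1/2}}{g_t(x)-U_t}=1+\frac{U_t}{x}+\frac{U_t^2-3t}{x^2}+O_R(|x|^{-3})
$$
is a martingale. As in \cite{CDHKS}, it follows that $U_t$ and $U_t^2-3t$ are continuous local martingales. By L\'evy's theorem the limit is $\SLE_3$.

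For general $\Omega$, choose Jordan domains $\Omega^+$ and $\Omega^-$ that are uniformly close to $\Omega$ and flat near their target points. We obtain $\Omega^+$ by moving the plus arc inward and the minus arc outward, and $\Omega^-$ by doing the reverse. In a monotone coupling the contour of $\Omega_\delta$ lies between the other two. As the approximations improve, the laws of both outer curves tend to that of $\SLE_3$ in $\Omega$. Ordered curves with the same law coincide. So inside $\Omega$ the trace of any limit of the middle curve is that of a simple $\SLE_3$ curve. Since the limit can be parametrized by capacity, it is that curve.

Finally, rotate all domains by $\pi/2$. This shows that the same limit is also $\SLE_3$ in the coordinate $x+iy/\nu$. The probability that $\SLE_3$ passes to the left of a point is a strictly monotone function of the harmonic measure of the plus arc \cite{Schramm}. So one function is this harmonic measure in both coordinates. If $\nu\ne1$ it would satisfy $u_{xx}=u_{yy}=0$, which is impossible. Hence $\nu=1$, the limit does not depend on the subsequence, and Theorem \ref{thm-main} follows. \qed

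\subsection{Proofs of crossing facts}\label{subsec-crossproofs}

We use the theorem of K\"ohler-Schindler and Tassion \cite{KST}. For positively associated bond percolation on a square lattice, invariant under its symmetries, the probability of crossing a rectangle the long way is at least a homeomorphic image of the probability of crossing it the short way. The homeomorphism of $[0,1]$ depends only on the aspect ratio.

\begin{proof}[Proof of Lemma \ref{lem-rsw}]
Steps 1--4 adapt the arguments of \cite{DST,DT} for the random-cluster model. In these steps $\lambda$ is arbitrary, and the constants in Steps 1--3 do not depend on it. Let $\Lambda_n=[-n,n]^2$ in lattice units. Let $\mu^\pm_\Lambda$ be the extremal measures in $\Lambda$, and $\mu^\pm$ their infinite-volume limits.

\smallskip
{\em Step 1: duality.} In each face at least one diagonal has two vacant ends. Odd and even diagonals form dual lattices. So in a quadrilateral bounded alternately by plus and minus paths, either a plus path joins the plus sides or a minus path joins the minus sides. If a parity-reversing lattice symmetry exchanges these events, each has probability at least $1/2$. Likewise $\mu^+$ gives plus crossings of squares probability at least $1/2$. By \cite{KST}, it gives plus circuits in annuli probability at least $c$.

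\smallskip
{\em Step 2: a strip with opposite signs.} Take a strip of width $3m$, plus on one side and minus on the other, and consider plus paths in its middle third. We claim that a $\rho m\times m$ rectangle there is crossed lengthwise with probability at least $c(\rho)$. If this probability is less than $1/2$, then by duality and symmetry a plus path crosses the rectangle vertically with probability at least $1/2$.

Put $k=m/20$, and let $S_j$ be the interval $[(2j-1)k,(2j+1)k]$ on the lower edge of the middle third. Then $S_0$ is joined to the upper edge with probability at least $c$. It suffices to join $S_0$ to $S_2$ with probability at least $c$, because consecutive translates of such paths must intersect. There are two cases.

Suppose that with probability at least $c/2$ the connection can be made within $|x|<6k$. By FKG this event and its translate to $S_2$ occur together with probability at least $c^2/4$. Condition on the leftmost path from $S_0$ and the rightmost path from $S_2$. If they are disjoint, the region between them lies in a square of side $m$. Comparison with that square joins them with probability at least $1/2$.

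Otherwise $S_0$ is joined to the line $x=6k$ with probability at least $c/4$. Condition on the highest such path $P_1$, and on the rightmost path $P_2$ from $S_2$ to the upper edge, and suppose that they are disjoint. Reflect $P_1$ in the line, which we take to pass through face centers. The region under $P_1$ and its image is a symmetric quadrilateral, with plus sides $P_1$ and the right half of the base. Every path between these two sides crosses $P_2$. Comparison with this quadrilateral joins $P_1$ to $P_2$ with probability at least $1/2$.

\smallskip
{\em Step 3: renormalization.} Let $p_n$ be the $\mu^-_{\Lambda_{10n}}$-probability of a plus circuit in $\Lambda_{2n}$ surrounding $\Lambda_n$. We show that
\begin{equation}\label{eq-renorm}
p_{20n}\le C_0p_n^2\qquad(n\ge n_0).
\end{equation}
Take a rectangle that is plus on one long side and minus on the other three. Step 2, with signs exchanged, gives a lengthwise minus path within two thirds of the width from the plus side. Condition on the farthest such path and repeat. With probability at least $c$, this brings a minus path within any fixed fraction of the width.

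Under $\mu^-_{\Lambda_{200n}}$, both boxes $(\pm12n,0)+\Lambda_{2n}$ contain plus circuits of the kind counted by $p_n$ with probability at least $c\,p_{20n}$, by Step 1. Condition on the configurations in these boxes. With probability at least $c$, minus paths cross $\Lambda_{200n}$ in both bands $2n<|y|<3n$. Given the outermost such paths, Step 1 joins them on each side of each box with probability at least $1/16$. Each box is then surrounded by a minus circuit within its own translate of $\Lambda_{10n}$. The whole event has probability at most $p_n^2$, which proves (\ref{eq-renorm}).

\smallskip
{\em Step 4: uniqueness holds if and only if $p_n\ge1/(2C_0)$ for all $n\ge n_0$.} If these bounds hold, then $\mu^-$ has arbitrarily large plus circuits, so $\mu^-\ge\mu^+$. If one of them fails, then (\ref{eq-renorm}) gives $p_N\le e^{-N^c}$ for all large $N$ of the form $20^jn$. Suppose that nevertheless $\mu^+=\mu^-$.

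By Step 1, the plus cluster of an odd vertex $o$ reaches distance $r$ with probability at least $c/r$. It is almost surely finite, by Step 1 for minus circuits and tail triviality. So for infinitely many $r$ its radius is exactly $r$ with probability at least $r^{-3}$. On that event a minus circuit in $o+\Lambda_{r+2}$ surrounds it. Hence, with minus conditions outside this box, $o$ is joined to some specified vertex at distance $r$ with probability at least $cr^{-4}$. Take $N=20^jn$ between $100r$ and $2000r$. Boundedly many images of this connection under reflections, rotations and translations form a circuit counted by $p_N$. So $p_N\ge r^{-C}$, a contradiction.

Each $p_n$ is continuous in $\lambda$, so the set of activities with uniqueness is closed. In particular, at a critical activity there is a unique Gibbs measure $\mu$, and $p_n\ge c$. This is all that the proof of Lemma \ref{lem-mix} requires, so we may now use mixing.

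\smallskip
{\em Step 5: open circuits.} Let $q_n$ be the probability under $\mu^+_{\Lambda_{3n}}\otimes\mu^-_{\Lambda_{3n}}$ that an open path crosses $\Lambda_{2n}\setminus\Lambda_n$. It bounds the conditional probability of this event given everything outside $\Lambda_{3n}$. Suppose that some $q_n$ is below a small absolute constant. The same then holds at nearby activities. Counting chains of well-separated blocks shows that long open paths are exponentially unlikely there, and Lemma \ref{lem-switch} gives uniqueness in a neighborhood of $\lambda$. This contradicts criticality, so $q_n\ge c$.

By mixing, open paths cross rectangles the short way with $\mu\otimes\mu$-probability at least $c$. The edges with two open ends are positively associated. Their law is invariant under every symmetry $g$ of $\Z^2$: if $g$ reverses parity, use the map $(I,J)\mapsto(gJ,gI)$. So \cite{KST} gives open circuits under $\mu\otimes\mu$. Mixing gives them under any conditions outside $20B$, and the permitted pins only help.
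\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-touch}]
Fix $\rho'$ with $\eta\ll\rho'\ll\rho$. On a cylinder of circumference $4\rho$, let $\kappa_h$ be the value of $\kappa$ for the following two changes: changing the sign of the bottom, and moving a plus top from height $h$ to height $h+\eta$. By additivity and mixing, the sum of $\kappa_h$ over $h\in[\rho',2\rho']\cap\eta\Z$ is at most $C\rho/\rho'$. So some $\kappa_h$ is at most $C\eta\rho/\rho'^2$.

By Lemma \ref{lem-switch}, monotonicity and mixing, an open path in $Q_{3\rho/4}$ descends from depth $\eta$ to depth $h+\eta$ with probability at most $C\kappa_h$. Any other path of the kind in question travels a distance $\rho/4$ within depth $3\rho'$. Plus circuits of $J$ prevent this with probability at least $1-Ce^{-c\rho/\rho'}$. Let $\eta/\rho\to0$ and then $\rho'/\rho\to0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-harnack}]
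We use lattice units. Let $f$ be increasing and determined by $Q_s$, and let $\zeta\ge\zeta'$ be conditions outside $Q_{20s}$. Let $a(\zeta,\zeta')$ be the probability that an open path joins their sources to the outer boundary of $Q_{10s}$. We claim that
\begin{equation}\label{eq-harnack}
\E[f\mid\zeta]-\E[f\mid\zeta']\asymp a(\zeta,\zeta')\,\osc f_{10s}.
\end{equation}
This says that $f\mapsto f_{20s}$ maps the cone of increasing functions, modulo constants, into a set of bounded projective diameter. By Birkhoff's theorem \cite{Bir}, such a map contracts the projective metric by a factor less than $1$ that depends only on that diameter. Iteration gives part 1. Part 2 follows from (\ref{eq-harnack}) with $s=R/20$, since Lemma \ref{lem-rsw} then gives $a\ge c$.

For the upper bound in (\ref{eq-harnack}), switch every component without a source. Off the event defining $a$, this exchanges the values of $f_{10s}$ in the two copies.

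For the lower bound, impose in addition configurations $\xi\ge\xi'$ on $Q_s$. Write ``in'' and ``out'' for the two sets of sources. Let $D$ be a box of side $s$ at depth $10s$. Put $p=\P(\text{in}\lra D)$ and $m(\rho)=\P(\text{in}\lra\partial Q_\rho)$. We first show that $m(3s)\le Cp$, by the iteration familiar from the boundary Harnack principle.

A box of side $\ell$ in $Q_{3s}\setminus Q_{2s}$, at depth at least $\ell$, can be surrounded and linked to $D$ by $O(1+\log(s/\ell))$ open circuits. By FKG it is reached with probability at most $(Cs/\ell)^Cp$. With $\ell=1$, finite energy extends this to the even vertices next to the boundary, so $m(2s)\le s^Cp$. An open path from $\partial Q_\rho$ to $\partial Q_{\rho+\ell}$ either reaches depth $\ell/M$, or stays above that depth and survives about $M$ attempts to block it by plus circuits of $J$. Therefore
$$
m(\rho+\ell)\le C_M(s/\ell)^Cp+Ce^{-cM}m(\rho).
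$$
Take $M$ large, and iterate along $\rho=2s+2^{-j}s$ down to the lattice scale. This gives $m(3s)\le Cp$. In the same way, and by mixing, $a\le C\,\P(\text{out}\lra D)$. Adding an open circuit around $D$ gives
\begin{equation}\label{eq-glue}
\P(\text{in}\lra\text{out})\ge c\,a\,m(3s).
\end{equation}

Let $+$ and $-$ denote the extreme conditions outside $Q_{10s}$. For a configuration $\xi$ on $Q_s$ put
$$
L(\xi)=\frac{\P(\xi\mid\zeta)}{\P(\xi\mid\zeta')},\qquad L^+(\xi)=\frac{\P(\xi\mid+)}{\P(\xi\mid\zeta')}.
$$
By mixing both are comparable to $1$. By Lemma \ref{lem-switch} and mixing, the increment of $\log L^+$ from $\xi'$ to $\xi$ is at most $Cm(3s)$. By (\ref{eq-glue}), the increment of $\log L$ is at least $ca\,m(3s)$. So $L-caL^+$ is increasing, and FKG gives
$$
\E[f\mid\zeta]-\E[f\mid\zeta']\ge ca\,\bigl(\E[f\mid+]-\E[f\mid\zeta']\bigr).
$$
Symmetrically, the left side is at least $ca\,(\E[f\mid\zeta]-\E[f\mid-])$. Adding the two bounds proves (\ref{eq-harnack}).
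\end{proof}

\section{The strip (Theorem \ref{thm-strip})}\label{sec-strip}

We begin with compactness. By mixing, the kernel of a piece of the strip of macroscopic length, with at most one wall in its middle, is within constant factors of a multiple of a product of Perron vectors. For a piece of length $\beta\ge w$ without walls, the factors are at most $1+Ce^{-c\beta/w}$. The ratio of the traces of $e^{-\beta H}$ on $\cH_1$ and $\cH_0$ is $e^{-\kappa/2}$, where $\kappa$ refers to changing the signs of the two sides of the cylinder. Lemmas \ref{lem-rsw} and \ref{lem-mix} give $\kappa\asymp\beta/w$ for $\beta\ge w$. So $\Tr e^{-\beta H}$ is bounded in terms of $\beta/w$, the lowest energy $E_1$ in $\cH_1$ is comparable to $1/w$, and
\begin{equation}\label{eq-gap}
\Tr e^{-\beta H}\le1+Ce^{-c\beta/w}\qquad(\beta\ge w).
\end{equation}

Let $m_\delta(w)$ be the matrix element of $n_\delta\psi$ between the two Perron vectors. Its square is comparable to the factor by which two walls at distance $w$ multiply the partition function. So $m_\delta(2w)\asymp m_\delta(w)$, by mixing. Take $n_\delta=m_\delta(1)$. Then $e^{-\eps H}\psi e^{-\eps H}$ has bounded Hilbert--Schmidt norm for each $\eps>0$, and precompactness follows.

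For any limit, and $x>0$, write
$$
K_w(x)=\langle0|\psi e^{-xH}\psi|0\rangle=\sum_kc_ke^{-E_kx},\qquad
k_w(\pm x)=\langle0|\psi e^{-xH}\psi'|0\rangle=\sum_kd_ke^{-E_kx}.
$$
Here $0<E_1<E_2<\cdots$ are the distinct energies with $c_k>0$, which are not yet known. By the symmetry between top and bottom, and Cauchy--Schwarz, $|d_k|\le c_k$. Also $k_w(w)\asymp c_1=d_1$, and for large $w$ this lies between $w^{-C}$ and $w^C$.

\subsection{Two ways of switching}

For points $p_1,\dots,p_{2n}$ on the boundary, in cyclic order and with distinct abscissae, let $G(S)$ be the limiting correlation of walls at the points indexed by $S$.

\begin{lemma}\label{lem-pf}
In the strip, $G(\{1,\dots,2n\})=\Pf[G(\{i,j\})]_{i<j}$ and $\det[G(\{i,2n+1-j\})]_{i,j\le n}\ge0$. The Pfaffian formula also holds for $\langle\,\cdot\,\rangle_\beta$, if all the points lie on one side of the cylinder.
\end{lemma}

\begin{proof}
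Realize the pins by frozen particles in an extra row outside each side. The points cut the boundary into arcs, which we color alternately red and blue. On the cylinder the unmarked side is one more arc, and we sum over its two colors. Consider pairs $(I,J)$ whose boundary signs are opposite on red arcs and equal on blue arcs. At each $p_i$ exactly one copy has a wall. We let that wall range over all admissible positions in a window of $m$ lattice steps, where $1\ll m\ll1/\delta$.

A {\em red cluster} is a component of $I\triangle J$, and a {\em blue cluster} is a component of $I\triangle(J+e)$. The frozen particles of an arc lie in one cluster of the arc's color. Switching a red cluster preserves the weight, reverses the signs of its arcs, and passes the adjacent walls from one copy to the other. Switching a blue cluster, that is, exchanging $I$ and $J+e$ on it, does the same, except that the walls also move by one step.

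We truncate the strip very far away. At an end lying in a red arc we truncate $I$ and $J$ at the same column, and at a blue end we do this for $I$ and $J+e$. We merge the clusters of the two halves of an arc passing through an end. Clusters attached to arcs of the other color reach that end with probability $o(1)$, and the product of the two end factors does not depend on the signs. We can therefore normalize the weights so that the pairs in which $I$ has the walls $S$ have total weight $G(S)G(S^c)+o(1)$.

For a set $X$ of arcs let $\chi_X$ be the product of the signs of $I$ on them. Let $\mathsf R$ be the event that each red cluster contains an even number of the red arcs of $X$, and define $\mathsf B$ likewise for blue. Off $\mathsf R$, switching the first offending red cluster is an involution that reverses $\chi_X$. Off $\mathsf B$, do the same with the first offending blue cluster. Up to weight $o(1)$ this keeps the walls in their windows, and by Lemma \ref{lem-robust} below it preserves $\mathsf R$. Hence
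\begin{equation}\label{eq-fourier}
\sum_{(I,J)}\text{weight}\cdot\chi_X=\text{weight}(\mathsf R\cap\mathsf B)+o(1).
\end{equation}

We need one geometric observation.
\begin{equation}\label{eq-vacant}
\begin{minipage}{0.85\textwidth}
The vertices of $J+e$ on a blue path are joined by a path of diagonals whose vertices are vacant in both $I$ and $J$.
\end{minipage}
\end{equation}
Indeed, let $y,x,y'$ be consecutive on the path, with $x\in I$. All neighbors of $x$ are vacant in $I$, and $y,y'$ are vacant in $J$ because $y-e,y'-e\in J$. If $y,y'$ are diagonally adjacent we are done. If they are the horizontal neighbors of $x$, then $x\in J$, so all neighbors of $x$ are vacant in $J$. If they are its vertical neighbors, then $x-e$ is adjacent to $y-e\in J$, and we use the path $y,x-e,y'$.

The lattice edges and the diagonals of one parity form a planar graph. So by (\ref{eq-vacant}), a red connection cannot cross a blue one. If $X$ consists of four consecutive arcs, then $\mathsf R\cap\mathsf B$ is therefore empty. Every function $(-1)^{|S\cap U|}$ is some $\chi_X$, so (\ref{eq-fourier}) gives
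\begin{equation}\label{eq-signed}
\sum_S(-1)^{|S\cap U|}G(S)G(S^c)\ge0\quad\text{for all $U$, with equality if $n\ge2$ and $U=\{1,3\}$.}
\end{equation}

Let $M$ be antisymmetric, and let $D$ be diagonal with entries $-1$ on a set $V$ and $1$ elsewhere. The expansion of the Pfaffian of a sum gives
$$
\Pf(M-DMD)=\sum_S(-1)^{|S\cap U|}\Pf M_S\Pf M_{S^c},\qquad U=V\triangle\{1,3,\dots,2n-1\}.
$$
The left side vanishes unless $|V|=n$. So Pfaffians satisfy the equality in (\ref{eq-signed}). That equality determines $G(\{1,\dots,2n\})$ from smaller sets, and the Pfaffian formula follows by induction. For $V=\{1,\dots,n\}$ the left side is $2^n\det[M_{i,2n+1-j}]$, so the inequality in (\ref{eq-signed}) completes the proof.
\end{proof}

\begin{lemma}\label{lem-robust}
In the setting above, the pairs for which switching the cluster of a given blue arc changes the partition of the red arcs into clusters have total weight $o(1)$.
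\end{lemma}

\begin{proof}
Since switching is an involution, it suffices to treat red arcs $A,A'$ that are connected before the switch and not after it.

\smallskip
{\em Step 1: a triple point.} Call an unfrozen particle {\em moving} if the switch displaces it, or if it is within three steps of a wall. Frozen particles on red arcs are displaced only next to walls, so every red path from $A$ to $A'$ contains a moving particle. Take a minimal set $V$ of moving particles separating $A$ from $A'$. Delete them, and then switch the red cluster of $A'$.

In the new pair one of the clusters of $A$ and $A'$ is open and the other is anti-open. Each $v\in V$ is vacant in both copies and adjacent to both clusters. By (\ref{eq-vacant}), unless $v$ is next to a wall, it also has a neighbor joined to the blue arc by a doubly vacant diagonal path. In any pair at most two vertices have all these properties, since three would give a $K_{3,3}$ minor in a planar graph. So $|V|$ is bounded, and our map is boundedly many to one and changes weights by bounded factors. It remains to show that such a vertex $v$ is unlikely to exist.

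\smallskip
{\em Step 2: $v$ is not near the boundary.} Near any boundary point at least one copy has no wall. By symmetry, say that $J$ is plus there. The open cluster is attached to an arc on which $J$ is minus, so it comes from a macroscopic distance. By Lemma \ref{lem-touch} it is unlikely to come within a small distance $\eta$ of this part of the boundary. Plus circuits of $J$ likewise make it exponentially unlikely that $v$ is far out along the strip.

We may thus assume that $v$ lies in the middle of one of boundedly many boxes $Q$, each at a macroscopic distance from the boundary. By symmetry we may take $v$ even.

\smallskip
{\em Step 3: two contours.} Let $y$ be the neighbor of $v$ at which the doubly vacant path starts. Of the two neighbors at which the open and anti-open paths start, at least one, say $u$, is diagonally adjacent to $y$. Exchanging $I$ and $J$ if necessary, we may assume that $u\in I$. The vacant path, the diagonal $yu$ and the anti-open path form a crosscut $P$ of $Q$.

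No contour of $J$ crosses $P$. The contour $\gamma'$ of $J$ through the edge $vy$ crosses neither the vacant path nor the open path. So it cannot close up in $Q$, and it runs from $\partial Q$ to $\partial Q$ on the side of $P$ containing $v$. The contour of $I$ through $vy$ crosses $P$ exactly once, at $yu$. So one half of it, $\gamma$, runs from $\partial Q$ to that diagonal on the other side of $P$. Thus $\gamma$ and $\gamma'$ come within two lattice steps of each other, yet every curve in $Q$ from one to the other meets $P$.

Fix a large number $r$ of lattice steps. Follow $\gamma$ from $\partial Q$, and stop it at the first point $z_0$ within distance $r$ of $\gamma'$. We may assume that $z_0$ is macroscopically far from $\partial Q$. To see this, choose the radius of $Q$ at random, and cut the macroscopic contours of $J$ into a tight number of arcs of diameter about $\eps$. With high probability each such arc that lies inside $Q$ stays a macroscopic distance from $\partial Q$. So $\gamma'$ approaches $\partial Q$ only within $2\eps$ of its ends. There is a tight number of such ends. By independence, no macroscopic contour of $I$ comes within $3\eps$ of them, with probability tending to $1$ as $\eps\to0$.

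\smallskip
{\em Step 4: sealing.} Fix starting edges on $\partial Q$, and condition only on $\gamma'$ and on the stopped curve $\gamma$. Take a circle of radius $\ell=R\ge1000r$ about $z_0$, well inside $Q$. It meets both curves. If some point of it is within $\ell/100$ of both, replace it by the circle of radius $\ell/10$ about that point, and repeat. The curves are about $r$ apart or more, so this ends with a radius $\ell\ge r$. The final circle meets both curves and lies within $R/9$ of the first circle. It is the union of a set $U$ at distance at least $\ell/100$ from $\gamma$ and a set $U'$ at distance at least $\ell/100$ from $\gamma'$.

Cover the points at distance $\ell/600$ from $U$ by boundedly many much smaller balls, and ask for strong plus circuits of $I$ around all of them. At distance $\ell/300$ from $U$ ask similarly for strong minus circuits. Do the same for $U'$ in $J$. By Lemma \ref{lem-rsw} all this has conditional probability at least $c$.

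In each copy, each half of $P$ is a plus path, a strong plus path or a strong minus path. So if the circuits exist, then $P$ cannot meet $U$ or $U'$. But $P$ must meet the circle. Radii $R$ in geometric progression give trials in disjoint regions, and their number tends to infinity as $\delta\to0$. The conditional probability that $P$ exists is therefore $o(1)$. The expected number of pairs of starting edges whose contours both reach a given macroscopic depth in $Q$ is bounded, and the lemma follows.
\end{proof}

\subsection{The modes of a strip}

\begin{lemma}\label{lem-modes}
Every limit has the following properties.
\begin{enumerate}
\item $\psi=\sum_k\sqrt{c_k}\,(a_k+a_k^*)$, where the $a_k$ satisfy the canonical anticommutation relations and $a_k$ lowers the energy by $E_k$. The same holds for $\psi'$, with its own operators.
\item $|d_k|=c_k$ for all $k$, and $\int k_w(x)e^{ipx}\,dx=N/A(p)$, where $N>0$ and $A(p)=\prod_k(1+p^2/E_k^2)$.
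\end{enumerate}
In particular $K_w$ determines $k_w$.
\end{lemma}

\begin{proof}
Let $\psi_\omega$ be the part of $\psi$ that lowers the energy by $\omega$. It is defined on the span of the eigenvectors of $H$. By uniqueness of Laplace transforms, the four-point formula on the cylinder holds separately for each choice of four operators $\psi_\omega$. It gives $\langle Y^*Y\rangle_\beta=0$ for $Y=\{\psi_\omega,\psi_{\omega'}\}-\langle\{\psi_\omega,\psi_{\omega'}\}\rangle_\beta$. The state is faithful, so all anticommutators are scalars. Evaluating them in the vacuum gives part 1.

We prove $|d_n|=c_n$ by induction on $n$. A wall far to the left has a correlation with walls to its right that is an exponential combination of the functions $f_j$, if it is on the bottom, or $f_j'$, if it is on the top. Here $f_j$ equals $c_je^{-E_jx}$ on the bottom and $d_je^{-E_jx}$ on the top, and $f_j'$ is the same with the sides exchanged. By induction, $f_j'=\pm f_j$ for $j<n$. The function $F=f_n-(d_n/c_n)f_n'$ vanishes on the top. Suppose that it does not vanish on the bottom.

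Apply Lemma \ref{lem-pf} with rows given by one top wall and $n$ bottom walls, all translated far to the left. For columns take $n$ top points and then a bottom point $x>0$. The leading term of the wedge product of the rows is a nonzero multiple of $F\wedge f_1'\wedge\dots\wedge f_n'$. Expanding along the row $F$, we get $\epsilon(-1)^nF(x)\Delta_n\ge0$. Here $\epsilon$ is a fixed sign, and $\Delta_n\neq0$ is the determinant of $f_1',\dots,f_n'$ at the top points.

Now add one more row, a bottom wall at $0$, and one more top column. We get $\epsilon(-1)^{n+1}F(x)\Delta_{n+1}\ge0$, where $\Delta_{n+1}$ is the determinant of $f_1',\dots,f_n',k_w$ at the top points. These functions are linearly independent, so we can arrange that $\Delta_{n+1}\ne0$. Then $\Delta_n\Delta_{n+1}<0$. But Lemma \ref{lem-pf}, applied with $n$ top walls far to the left, with and without the wall at $0$, gives $\Delta_n\Delta_{n+1}\ge0$. So $F=0$, that is, $|d_n|=c_n$.

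Lemma \ref{lem-pf} also gives $\det[k_w(x_i-y_j)]\ge0$ for increasing sequences $x_i,y_j$. In particular $k_w$ is log-concave, so it extends continuously to $0$ and is integrable. By Schoenberg's theorem \cite{Sch}, an even, integrable, nonzero function with this property has Fourier transform $Ne^{-gp^2}/\prod_j(1+p^2/e_j^2)$, with $g\ge0$, $e_j>0$ and $\sum e_j^{-2}<\infty$. Comparing poles, we see that the $e_j$ are the $E_j$, each occurring once.

Finally, $g=0$. If $g>0$ and there are infinitely many poles, then the residues give $|d_j|\ge e^{gE_j^2/2}$ for large $j$, and the series for $k_w$ diverges. If $g>0$ and there are finitely many, then $k_w$ is entire, so it equals $\sum d_je^{-E_jx}$ on all of $\R$ and is not integrable.
\end{proof}

\subsection{Widening the strip}

By Lemma \ref{lem-modes} we have $\psi'(x)\psi'(x+\eps)=K_w(\eps)+\eps T'(x)+o(\eps)$, where $T'$ is a normal-ordered quadratic operator. With bottom walls at $a<b$, the Pfaffian formula gives
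\begin{equation}\label{eq-Tab}
\langle T'(x)\rangle_{a,b}=\frac{k_w'(a-x)k_w(b-x)-k_w(a-x)k_w'(b-x)}{K_w(b-a)},
\end{equation}
which is positive for $a<x<b$. On the cylinder the anticommutation relations give
\begin{equation}\label{eq-Tbeta}
\langle T'\rangle_\beta=\sum_k\frac{2E_kc_k}{1+e^{\beta E_k}}.
\end{equation}
The next lemma is a version of Hadamard's variational formula.

\begin{lemma}\label{lem-hadamard}
Along a subsequence, $K_w$, $k_w$ and $\Tr e^{-\beta H}$ converge for all $w$, and the limits are continuous in $w$. There is a constant $\vartheta\in(0,\infty)$ such that
\begin{equation}\label{eq-hadamard}
\partial_wK_w=-2\vartheta\,(k_w*k_w)',\qquad\partial_w\log\Tr e^{-\beta H}=\vartheta\beta\,\langle T'\rangle_\beta .
\end{equation}
\end{lemma}

\begin{proof}
By an {\em environment} we mean a strip or cylinder with plus top and some boundary condition on the bottom. For the cylinder we sum over the sign of the bottom. To add a row, first add its even vertices, which are isolated. Then raise the activity $t$ of the formerly pinned vertices $u$ from $0$ to $\lambda$. We have $\partial_t\log Z=\sum_u\P(u\in I)/t$.

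Fix $u$, at abscissa $x$. Let $\cE_0$ be the all-plus strip of width $1$, and let $\cE_1$ be the same with bottom walls at $x\pm1$. For environments $\cE,\cE'$ of a common width $w$, consider
$$
\rho(f)=\frac{\E_{\cE}f-\E_{\cE'}f}{\E_{\cE_1}f-\E_{\cE_0}f}.
$$
By Lemma \ref{lem-harnack}, $\rho$ is bounded on decreasing functions supported within $O(\eps)$ of $u$, and it varies among them by $O(\eps^\alpha)$.

We use three such functions. The first is ${\bf 1}[u\in I]$. The second is the indicator that all even vertices are vacant in a box of side $\eps$ at depth $\eps$ below $u$. The third, used for $t=0$, is the factor by which top walls at $x$ and $x+\eps$ multiply the conditional partition function of $Q_{2\eps}$.

For the second function, Lemmas \ref{lem-switch} and \ref{lem-touch} show that replacing $t$ by $0$ changes each expectation by a factor $1+o(1)$ as $\delta\to0$. By Lemmas \ref{lem-switch} and \ref{lem-rsw}, the denominator of $\rho$ is at least $c(\eps)$ times these expectations. So we may pass from the first function to the second, set $t=0$, and pass to the third. Letting $\delta\to0$ and then $\eps\to0$, we obtain
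\begin{equation}\label{eq-response}
\frac{\P_{\cE}(u\in I)-\P_{\cE'}(u\in I)}{t}=\theta_\delta(t)\bigl(\langle T'(x)\rangle_{\cE}-\langle T'(x)\rangle_{\cE'}+o(1)\bigr).
\end{equation}
This holds uniformly in $t$, along any subsequence on which the operators for widths $1$ and $w$ converge. The factor $\theta_\delta(t)>0$ is defined by $\cE_0$ and $\cE_1$ alone, so it does not depend on $w$. Locally uniformly in $w$, the left side is $O(\theta_\delta(t))$. By mixing, this bound improves by a factor $e^{-c|x|}$ when $\cE$ and $\cE'$ differ only in a bounded region.

Put $\vartheta_\delta=(2\delta^2)^{-1}\int_0^\lambda\theta_\delta(t)\,dt$, and take $\cE,\cE'$ to be the strips with and without walls at $a,b$. The left side of (\ref{eq-response}) is then nonnegative. By Lemma \ref{lem-harnack} it is at least $c\,\theta_\delta(t)$ for $x$ well between the walls. Integrating over $t$, and summing over $u$ and over rows, gives the increment in $w$ of the discrete version of $\log K_w(b-a)$. This increment is bounded. So $\vartheta_\delta$ is bounded, and the discrete $K_w$ and traces are locally uniformly Lipschitz in $w$.

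Pass to a subsequence on which they converge and $\vartheta_\delta\to\vartheta$. By Lemma \ref{lem-modes}, $K_w$ determines $k_w$, (\ref{eq-Tab}) and (\ref{eq-Tbeta}). These quantities therefore converge whenever the widths converge to $w$, which also makes them continuous in $w$. Dominated convergence now gives the first equation in (\ref{eq-hadamard}). Taking $\cE$ to be the cylinder and $\cE'$ the strip gives the second. Finally, $K_w(x)$ increases with $w$, and it tends to $0$ as $w\to0$ because $E_1\ge c/w$. So $\vartheta>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-strip}]
Put $s=2\vartheta w$, and write a dot for $\partial_s$. Since $k_w$ is continuous in $w$, so is the entire function $A$, and so are its simple zeros $\pm iE_k$. Multiply the first equation of (\ref{eq-hadamard}) by $e^{zx}$, integrate over $x>1$, and take contour integrals around $z=E_k$. This shows that $c_k$ and $E_k$ are continuously differentiable. Comparing the double poles gives $c_k\dot E_k=-E_kd_k^2$, so
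\begin{equation}\label{eq-Edot}
\dot E_k=-c_kE_k.
\end{equation}

Since $\sum E_k^{-2}$ is finite, (\ref{eq-Edot}) shows that $\int_0^\infty xK_w(x)\,dx=\sum c_kE_k^{-2}$ is finite for almost every $w$. By monotonicity it is finite for all $w$. So we may define
$$
r(p)=2\int_0^\infty K_w(x)\sin px\,dx=\sum_k\frac{2c_kp}{p^2+E_k^2}.
$$
Equations (\ref{eq-hadamard}) and (\ref{eq-Edot}) become
\begin{equation}\label{eq-ode}
\dot r=pN^2/A^2,\qquad\dot A=prA.
\end{equation}
By monotone convergence, $r\to0$ and $A\to1$ as $s\to0$.

We claim that $N$ is constant. The function $B=rA$ is entire in $p$, and
$$
\dot A=pB,\qquad\dot B=pD,\qquad\text{where }D=(B^2+N^2)/A.
$$
By Cauchy's formula, differentiability in $s$ extends across the zeros of $A$. In particular $D$ is entire and continuous in $s$. Put $Y=N^2=AD-B^2$. Given $s_0$, choose $p=iE_1(s_0)$, so that $A(s_0)=0$ and $B(s_0)^2=-Y$. Then $Y$ is differentiable at $s_0$, with $\dot Y=-pBD$.

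This expression is continuous in $s_0$. So $Y$, and hence $D$, is continuously differentiable, and $\dot Y=A\dot D-pBD$ for every $p$. Differentiating again at the zero of $A$ gives $\ddot Y=-p^2D^2$. Thus $\dot Y^2=Y\ddot Y$, and $\log N$ is affine in $w$. On the other hand, log-concavity gives $2wk_w(w)\le N\le2c_1/E_1$, so $N$ lies between two powers of $w$ for large $w$. This proves the claim.

Now (\ref{eq-ode}) has the solution $A=\cosh(Nsp)$, $r=N\tanh(Nsp)$. So $E_k=(k-\frac12)\pi/W$ with $W=Ns=\nu w$, where $\nu=2\vartheta N$, and $c_k=N/W$. Multiplying $n_\delta$ by a constant, we get $c_k=\pi/W$.

By (\ref{eq-Tbeta}), (\ref{eq-hadamard}) and (\ref{eq-Edot}), the functions $\log\Tr e^{-\beta H}$ and $\sum_k\log(1+e^{-\beta E_k})$ have the same derivative in $w$. By (\ref{eq-gap}) both vanish as $w\to0$, so they are equal. Hence the Fock space generated from $|0\rangle$ by the $a_k^*$ is the whole Hilbert space.

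Finally, the residues of $1/\cosh$ give $d_k=(-1)^{k-1}c_k$. By Wick's rule, the operator displayed for $\psi'$ in Theorem \ref{thm-strip} has the correlations with bottom walls prescribed by Lemma \ref{lem-pf}. These correlations determine all its matrix elements, so it equals $\psi'$.
\end{proof}

\section{Conformal covariance (Theorem \ref{thm-cov})}\label{sec-cov}

Throughout this section $z=x+i\nu y$, and we pass to further subsequences whenever convenient. In a strip with bottom $y=0$, define
$$
\psi(z)=\sqrt{\tfrac\pi W}\sum_k\bigl(a_ke^{E_kz}+a_k^*e^{-E_kz}\bigr),\qquad
T(z)=\lim_{\eps\to0}\frac{\psi(z)\psi(z+\eps)-1/\eps}{\eps}.
$$
The two-point function is $K(z)=\pi/(2W\sinh(\pi z/2W))$. Theorem \ref{thm-strip} gives $\psi'(x)=i\psi(x+iW)\Gamma$. So $T$, evaluated on either side of the strip, describes a pair of nearby walls on that side. Wick's rule gives
\begin{equation}\label{eq-ope}
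T(z)\psi(b)=\frac{\psi(b)}{(z-b)^2}+\frac{2\,\partial\psi(b)}{z-b}+O(1).
\end{equation}
We first prove (\ref{eq-cov}) for surfaces whose boundary is entirely horizontal, and then approximate.

\subsection{Slit surfaces}

A {\em slit surface} is a simply connected surface, immersed in the plane, with finitely many sides, all horizontal. The sides meet at {\em tips} of angle $2\pi$, and the ends of the surface are horizontal half-strips. We assume that the two vertical segments leaving each tip end at interior points of sides. These {\em cuts} divide the surface into {\em slabs}, each of which is a piece of a strip. We discretize the surface, truncating its ends at a distance that tends to infinity.

Put walls at two points $a,b$ that are not on cuts. For another such boundary point $x$, let $\cT_b(x)$ be the limiting expectation of $T(x)$. The parts of the surface to the left and right of a slab act on it as vectors. By mixing, their norms are comparable to the partition function, in the sense that the normalized vectors have pairing at least $c$ across the slab.

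So Theorem \ref{thm-strip} expresses $\cT_b$ in each slab through matrix elements of $T(z)$. The operator $\sum\alpha_ka_k$ has norm $\|\alpha\|_2$, so after normal ordering these matrix elements converge for all $z$ in the slab. Thus $\cT_b$ extends meromorphically to each slab. It is real on both sides, and its only poles are at the walls, where they are given by (\ref{eq-ope}). We must show that these extensions match across the cuts. We use a standard fact about positive kernels.

\begin{lemma}\label{lem-kernel}
Let $D\subset\C^n$ be open, convex and invariant under conjugation, and let $S\subset D\cap\R^n$ be dense in some open subset of $\R^n$. Let $G$ be holomorphic on $D\times D$. If $F:S\to\R$ satisfies $(\sum c_iF(x_i))^2\le\sum c_ic_jG(x_i,x_j)$ for all finite real combinations, then $F$ extends holomorphically to $D$.
\end{lemma}

\begin{proof}
We may take $G$ symmetric. On $S$ it is the Gram kernel of vectors $v(x)$, and $F(x)=\langle v(x),y\rangle$ for some $y$. Divided differences show that $v$ is smooth on the open set, with $\|\partial^kv\|^2=(\partial^k\otimes\partial^k)G$. By Cauchy's estimates, its Taylor series converges in every polydisc in $D$ with the given center. The sum has Gram kernel $G(z,\bar z')$, so we can repeat the argument and continue it to all of $D$. Its inner product with $v(x)$ is $G(z,x)$ for every $x\in S$, so it agrees with $v$ on $S$.
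\end{proof}

\begin{lemma}\label{lem-cut}
The function $\cT_b$ is holomorphic across every cut, except possibly at its tip.
\end{lemma}

\begin{proof}
Say that the cut has length $h$ and ends at a point $x_0$ of a side lying below it. Take vertical sections of the two adjacent slabs, at $x_1<x_0<x_2$, close to $x_0$. Let $\Sigma'$ be the part of the surface between them. Doubling $\Sigma'$ across both sections gives a ring. One boundary component of the ring is a horizontal circle of length $\beta=2(x_2-x_1)$, and the ring contains the flat cylinder of height $h$ over this circle. Fix $h'<h$, and let $R=(x_1,x_1+\beta)\times(-\nu h',\nu h')$.

Let $N_{2n}$ be the product of $2n$ walls on this circle, with all contractions $1/(x'-x)$ subtracted as in Wick ordering. Consider first the flat cylinder of height $2h'$, with equal signs on its two sides. Its partition functions are traces against $(1+\Gamma)e^{-\beta H}$. By Wick's rule the two traces are Pfaffians, with kernels $\sum_{m\in\Z}(\mp1)^mK(z+m\beta)$. These kernels have poles only on $\beta\Z+2iW\Z$, where $W=2\nu h'$. So the correlation of $N_{2n}$ on the bottom with $N_{2n}$ on the top is holomorphic on $R^{2n}\times R^{2n}$: the poles at coinciding points have been subtracted, and no others are reached.

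Next, let $O$ be a finite real combination of insertions $N_{2n}$. Condition on the row at height $h'$. By mixing, the laws of this row in the ring and in the flat cylinder are comparable. So Cauchy--Schwarz and reflection in the row give
$$
\langle O\rangle_{\rm ring}^2\le C\,\E_{\rm cyl}\bigl[\E[O\mid\text{row}]^2\bigr]=C\,\langle O\cdot O^{\rm top}\rangle_{\rm cyl}.
$$
We take limits at rational positions. By Lemma \ref{lem-kernel}, $\langle N_{2n}\rangle_{\rm ring}$ is holomorphic on $R^{2n}$.

Finally, let $O$ be a combination of insertions $N_2$ in $(x_1,x_2)$, and condition on the two vertical sections. In the same way,
$$
\langle O\rangle_{\rm surface}^2\le C\,\langle O\cdot O^{\rm mirror}\rangle_{\rm ring}.
$$
The kernel on the right is built from $\langle N_4\rangle_{\rm ring}$, $\langle N_2\rangle_{\rm ring}$ and contractions between the two halves of the ring. So Lemma \ref{lem-kernel} applies again, and $\langle N_2\rangle_{\rm surface}$ is holomorphic when both variables lie in $(x_1,x_2)\times(-\nu h',\nu h')$. Its derivative on the diagonal is $\cT_b$. Now let $h'\to h$.
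\end{proof}

Let $b'$ be another position of the second wall, on the same side of the same slab, and put $q=\cT_b-\cT_{b'}$. By reflection, $q\,dz^2$ is a quadratic differential on the double of the surface, which is a sphere.

\begin{lemma}\label{lem-tip}
The differential $q\,dz^2$ is holomorphic at the tips and at the ends.
\end{lemma}

\begin{proof}
At an end the far vector is the vacuum. So $q=O(e^{-(E_1+E_2)|x|})=O(e^{-2\pi|x|/W})$, which is the required bound in the local coordinate $e^{\mp\pi z/W}$.

Now put a tip at $0$, and let $\zeta=\sqrt z$. We first exclude an essential singularity. Consider a point of an adjacent slab with small abscissa $x$. Let $X$ and $Y$ be the positive vectors given by the two parts of the surface outside the sections at $x/2$ and $3x/2$. Near its section, each part agrees with a half-infinite strip, except along a horizontal ray that starts at distance comparable to $|x|$. There is a screen of $O(\log(1/|x|))$ clean balls between the section and the set on which they differ.

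By mixing, $X/\|X\|$ and $Y/\|Y\|$ therefore dominate $|x|^C$ times the Perron vector of the slab. Hence $\|X\|\|Y\|\le|x|^{-C}\langle X|e^{-|x|H}|Y\rangle$. The operator $e^{-|x|H/2}T(i\nu y)e^{-|x|H/2}$ has norm $O(x^{-2})$. So $|q(z)|\le|\mathrm{Re}\,z|^{-C}$ near the tip. Since $\log|q|$ is subharmonic, $q$ has at most a pole in $\zeta$.

Next let $x$ be a boundary point at distance $r$ from the tip. The insertion of walls at $x$ and $x+\eps$ is a monotone function. By Lemma \ref{lem-harnack}, (\ref{eq-Tab}) and Theorem \ref{thm-strip}, its conditional expectation given the outside of $Q_{r/2}$ has oscillation $O(\eps r^{-2})$. By mixing, moving the wall from $b$ to $b'$ changes the law within distance $2r$ of the tip by $O(r^\alpha)$ in total variation. So $q(x)=O(r^{\alpha-2})$, and $q\,dz^2=4\zeta^2q\,d\zeta^2$ has at most a simple pole.

The two boundary conditions are ordered, and both sides of the tip carry the same sign. So $q$ has the same sign on both sides, and this excludes a simple pole.
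\end{proof}

By (\ref{eq-ope}), $q\,dz^2$ has double poles at $b$ and $b'$, with coefficients $1$ and $-1$, at most a simple pole at $a$, and no other poles. The same is true of
$$
\left(\frac{1}{(\varphi-\varphi(b))^2}-\frac{1}{(\varphi-\varphi(b'))^2}\right)d\varphi^2.
$$
A quadratic differential on the sphere with at most three simple poles is zero, so the two are equal. Comparing residues at $b$ gives
$$
2\,\partial_b\log Z(b)=\varphi''(b)/\varphi'(b).
$$
This is (\ref{eq-cov}) for $b,c$ in one slab. The limit has no jump at the foot of a cut. Indeed, by mixing, moving a wall a distance $\eta$ has the same effect as in a strip, up to a factor $1+O(\eta^\alpha)$. So (\ref{eq-cov}) holds for any two points on one side of a slit surface.

\subsection{General domains}

Order $b$ and $c$ so that moving the wall from $b$ to $c$ enlarges the plus arc. Then $V=Z(c)/Z(b)$ is the expectation of an increasing function. It increases if the plus arc moves inward or the minus arc moves outward. Write $V^*$ for the right side of (\ref{eq-cov}). It suffices to prove that
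\begin{equation}\label{eq-upper}
\limsup_{\delta\to0}V(\Omega_\delta)\le V^*(\Omega),
\end{equation}
since exchanging plus with minus and $b$ with $c$ gives the lower bound.

\medskip
{\em Polygons.} First let $D$ be a compact disc with polygonal boundary, immersed in the plane together with a collar. Approximate it by a rectilinear disc that agrees with it near $[b,c]$, and that elsewhere has its plus arc slightly inside $D$ and its minus arc slightly outside. We put the change of sign near $a$ on a horizontal side. Replace each vertical side by a comb of outward half-strips of width about $\eta$, and perturb the tips so that their abscissae are distinct. This gives a slit surface.

Close the teeth on the plus arc by plus pins, at a small fixed distance from their mouths. The resulting value of $V$ is at least $V(D)$. An open path gets through a tooth with probability at most $e^{-c/\eta}$. So by Lemma \ref{lem-switch}, closing the teeth changes $\log V$ by $O(\eta^{-1}e^{-c/\eta})$. Let $\eta\to0$, and then let the rectilinear disc tend to $D$. The conformal maps converge, so (\ref{eq-upper}) holds for $D$.

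\medskip
{\em Rough domains.} Now let $\Omega_\delta$ be as in Theorem \ref{thm-cov}. Its plus arc can be moved inward, but there may be no room in the plane to move its minus arc outward. We make room on a covering surface. Take $\sigma$ to be a closed segment with $b$ and $c$ in its interior.

Choose $z_0\in\Omega$ close to a prime end of the minus arc near $a$. Along a subsequence, the nearest points of $\partial\Omega_\delta$ to $z_0$ converge to a point $p$. By Beurling's estimate they are reached on the minus arc. Let $L$ be a polygonal crosscut that starts at the plus end of $\sigma$, follows the plus arc closely in the conformal coordinate, and ends with the segment $z_0p$. Put plus pins along $L$, continued by a length $o(1)$ to the discrete boundary. This increases $V$.

Let $U_\delta$ and $U$ be the components adjacent to $\sigma$ that remain in $\Omega_\delta$ and $\Omega$. Discard the pins not on $\partial U_\delta$. We may assume that the minus arcs of $U_\delta$ converge uniformly to a curve $\Upsilon$.

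Choose a finite $\eps$-dense set of points on $\Upsilon\setminus\sigma$, and add to it $p$ and the minus end of $\sigma$. Impose the minus condition on squares of side $\rho$ centered at these points. Each square is surrounded by about $\log(1/\rho)$ screens, each of boundedly many clean balls. At $p$ this uses the disc about $z_0$, which keeps the minus pins away from the last segment of $L$. So $\log V$ changes by $O_\eps(\rho^\alpha)$.

Let $F$ be the union of $\sigma$, $L$ and the squares. Let $U_\delta'$ be the component of $U_\delta\setminus F$ adjacent to $[b,c]$. It is simply connected, so it lifts to the universal cover of $\C\setminus F$.

These lifts stay in a bounded set as $\delta\to0$. Indeed, the minus arc consists of boundedly many pieces of diameter at most $\rho/10$, and $\partial U_\delta'$ visits them in order. So $\partial U_\delta'$ consists of boundedly many simple arcs, each lying in the union of $\partial F$ and one ball of radius $\rho/10$. Such an arc has a lift of bounded diameter, because its total length along $\partial F$ is bounded.

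Hence all the lifts lie in one immersed polygon $D$ in the cover, whose boundary contains the relevant lift of $\sigma\cup L$ outside the squares. Make $D$ plus on that lift from the wall to the square at $p$, and minus on the rest of its boundary. Then $V(U_\delta')\le V(D)$, and the polygonal case gives
$$
\limsup_{\delta\to0}V(\Omega_\delta)\le\bigl(1+O_\eps(\rho^\alpha)\bigr)V^*(D).
$$

Let $\eps\to0$, with $\rho\to0$ fast enough. We claim that $V^*(D)\to V^*(U)$. Let $f$ be the Riemann map from the unit disc to $D$, normalized at a fixed point of $U$ and followed by projection to the plane. These maps omit a segment, so they form a normal family. Each $D$ contains a fixed ball about the base point, so a limit $f_0$ is not constant. By Hurwitz's theorem $f_0$ omits $\sigma\cup L\cup\Upsilon$, so it maps into $U$.

Every compact subset of $U$ eventually lifts into $D$. So the inverse branches of $f$ converge to a map $g$ on $U$ with $f_0\circ g=\mathrm{id}$. Then $g\circ f_0$ is the identity on an open set, hence everywhere, and $f_0$ is the Riemann map of $U$. By reflection, the convergence extends to the interiors of the segments of $\sigma$ and $L$. A short final piece of $L$ has uniformly small harmonic measure in $D$, because planar Brownian motion is unlikely to hit it before the rest of $L$. So the marked point converges too, and the claim follows.

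Finally, let $L$ approach the plus arc of $\Omega$. Then $V^*(U)\to V^*(\Omega)$. This proves (\ref{eq-upper}) and Theorem \ref{thm-cov}. \qed

\section{Concluding remarks}\label{sec-remarks}

\begin{itemize}
\item We have not proved that there is only one critical activity, nor improved the bounds on its value. Theorem \ref{thm-main} holds at every critical activity, so every passage between uniqueness and coexistence has Ising contours. Monotonicity in $\lambda$ remains open.

\item Since $\nu=1$ along every subsequence, Theorem \ref{thm-cov} holds in the usual complex structure without passing to a subsequence. Likewise the transfer matrix of a critical strip of $h$ rows has low-lying gaps asymptotic to sums of distinct numbers $(k-\frac12)\pi/h$. This is the spectrum predicted by conformal field theory with central charge $1/2$.

\item Beyond monotonicity, the Markov property and the lattice symmetries, the model enters through three facts: each face has a vacant diagonal, Lemma \ref{lem-switch} is exact, and (\ref{eq-vacant}) holds. It would be interesting to find replacements for the antiferromagnetic Ising model in a field.

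\item We expect that the full family of contours converges to $\mathrm{CLE}_3$, and that staggered correlations decay with exponent $1/4$. Neither statement is proved here.
\end{itemize}

\end{document}
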